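\documentclass[11pt]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amssymb,amsmath}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{thm}{Theorem}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\def\BC{\mathbb C}
\def\BZ{\mathbb Z}
\def\BR{\mathbb R}
\def\BQ{\mathbb Q}
\def\BF{\mathbb F}
\def\BH{\mathbb H}
\def\al{\alpha}
\def\ve{\varepsilon}
\def\la{\langle}
\def\ra{\rangle}
\def\tP{\widetilde\Pi}
\def\vol{\operatorname{vol}}
\def\rk{\operatorname{rk}}
\def\coker{\operatorname{coker}}
\def\Im{\operatorname{Im}}
\def\Re{\operatorname{Re}}
\def\totr{\overset{\mathrm{tr}}\longrightarrow}

\begin{document}

\title[Torsion growth attains the volume bound]{Homology torsion in finite coverings attains the volume bound}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that L\^e's upper bound $\vol/6\pi$ for the growth of homology torsion in finite coverings of an irreducible oriented 3-manifold is attained along a cofinal tower.
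\end{abstract}

\maketitle

\section{Introduction}

\subsection{Coverings with large homology torsion}
Throughout, $X$ is a compact, connected, orientable, irreducible 3-manifold whose boundary is empty or consists of tori, and $\Pi=\pi_1(X)$. We write $\vol(X)$ for the total volume of the hyperbolic pieces of $X$. A subgroup $\Gamma\le\Pi$ of finite index determines a covering $X_\Gamma$, and $t_1(\Gamma)$ denotes the order of the torsion subgroup of $H_1(X_\Gamma,\BZ)$.

Our main result is a lower bound for this order.

\begin{thm}\label{thm.1}
For every $\ve>0$ there is a subgroup $\Gamma\le\Pi$ of finite index with
$$\frac{\ln t_1(\Gamma)}{[\Pi:\Gamma]}\ \ge\ \frac{\vol(X)}{6\pi}-\ve .$$
\end{thm}

\subsection{The trace limit}
Following \cite{Le2}, write $\Gamma_k\totr1$ if, for each $g\ne1$ in $\Pi$, the proportion of cosets of $\Gamma_k$ fixed by $g$ tends to $0$. L\^e \cite[Theorem 2]{Le2} proved that every such sequence satisfies
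\begin{equation}\label{eq.Le}
\limsup_{k\to\infty}\frac{\ln t_1(\Gamma_k)}{[\Pi:\Gamma_k]}\le\frac{\vol(X)}{6\pi}.
\end{equation}
He conjectured that the constant is optimal \cite[Conjecture 1(b)]{Le2}. Theorem \ref{thm.1} can be applied to any finite covering of $X$, and this proves the conjecture.

\begin{thm}\label{thm.2}
There are subgroups $\Gamma_1\ge\Gamma_2\ge\cdots$ of finite index in $\Pi$ such that every subgroup of finite index contains some $\Gamma_k$, and
$$\lim_{k\to\infty}\frac{\ln t_1(\Gamma_k)}{[\Pi:\Gamma_k]}=\frac{\vol(X)}{6\pi}.$$
In particular $\Gamma_k\totr1$, and \eqref{eq.Le} is sharp for every $X$.
\end{thm}

When $X$ is closed and hyperbolic, the injectivity radius of $X_{\Gamma_k}$ tends to infinity. We do not obtain normal subgroups. Thus part (a) of L\^e's conjecture, which asks for them, is not settled here. Neither are the conjectures of Bergeron--Venkatesh \cite{BV} and L\"uck \cite{Lu2} on congruence and normal towers.

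\subsection{Profinite completions}
Theorem \ref{thm.2} and \eqref{eq.Le} together express the volume through the abelianizations of subgroups of finite index.

\begin{cor}\label{cor.3}
The profinite completion of $\Pi$ determines $\vol(X)$ among manifolds $X$ as above.
\end{cor}

For hyperbolic manifolds this gives another proof of a consequence of Xu's profinite rigidity theorem \cite{Xu}.

\subsection{Abelian coverings and the method}
In abelian coverings, torsion growth is measured by the Mahler measure of an Alexander polynomial \cite{Le1}. One would like to compare this with the Fuglede--Kadison determinant of a Jacobian of $\Pi$, whose logarithm is $\vol(X)/6\pi$. The Jacobian is not invertible, however, and a few very small singular values in a finite covering could spoil the comparison.

We remove this difficulty by a surgery near a quasi-Fuchsian surface $S$. The surgery introduces a variable $z$, and at $z=2i$ the new Jacobian is invertible over the reduced group $C^*$-algebra. Its determinant is therefore approximated along strongly convergent representations. Moving $z$ back to the unit circle costs a constant depending only on $S$, which is negligible when $S$ lies in a covering of large degree.

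The surgered manifold does not cover $X$. But we show that the effect of the surgery on twisted homology can be reproduced by inserting a fixed piece of another covering.

\subsection{Related results}
Exponential growth is known for strongly acyclic coefficients \cite{BV}. For integer coefficients, Liu \cite{Liu} found exhausting non-normal towers with exponential growth over each closed hyperbolic 3-manifold, and Ascari and Fruchter \cite{AF} did so for certain graphs of free groups. These results give neither trace convergence nor the sharp rate. To our knowledge, no sequence $\Gamma_k\totr1$ with positive growth was known for any $X$. In the other direction, Guo \cite{Guo} constructed exhausting towers of cusped manifolds with no torsion, and Kammeyer \cite{Ka} disproved the general determinant approximation conjecture.

Several of our ideas have earlier sources. Using nearly geodesic surfaces \cite{KM,KW} in place of 2-cells, followed by separability or a virtual retraction, is due to Sun \cite{Sun1,Sun2}; see also \cite{CG}. The representations in Appendix \ref{app.A} are modelled on those of Magee--Thomas \cite{MT} and Gao, Kunnawalkam Elayavalli, Manzoor and Patchell \cite{GKMP}. Bounding a logarithmic integral from below by moving a parameter off the unit circle goes back to Herman \cite{He}.

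\subsection{Organization}
Section \ref{sec.2} collects estimates for Mahler measures of modules. Section \ref{sec.3} describes the surgery and bounds its determinant. Section \ref{sec.4} reproduces the surgery inside a finite covering. The main results are proved in Section \ref{sec.5}. Two adaptations of known arguments are postponed to the appendices.

\section{Mahler measure and torsion estimates}\label{sec.2}
In this section we fix notation for abelian coverings and estimate the effect of exchanging one piece of a manifold for another.

\subsection{Mahler measure of a module}
Let $\Lambda$ be the integral group ring of a lattice $\BZ^d$, and let $\BF$ be its field of fractions. For $0\ne f\in\Lambda$, let $\mu(f)\ge0$ be the mean of $\ln|f|$ over the unit torus. For a finitely generated $\Lambda$-module $A$, let $\mu(A)$ be $\mu$ of the order of its torsion submodule.

Orders are multiplicative, so $\mu$ is additive on short exact sequences of torsion modules. Hence
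\begin{equation}\label{eq.mu}
\mu(A)\le\mu(\ker f)+\mu(A')\qquad\text{if $f:A\to A'$ has torsion kernel.}
\end{equation}
If $B$ is a square matrix with $\det B\neq 0$, then $\mu(\coker B)=\mu(\det B)$.

A \emph{permutation system} on a finite complex $W$ is a local system $E=\BZ[\Omega]$, where $\Omega$ carries commuting actions of $\pi_1(W)$ and $\BZ^d$, the second one free with finitely many orbits. Then $E$ is a free $\Lambda$-module. It describes a $\BZ^d$-covering of a possibly disconnected covering of $W$ of degree $\rk E$, and $H_*(W;E)$ is the homology of this $\BZ^d$-covering. We put $E_\BF=E\otimes_\Lambda\BF$.

\begin{theorem}[L\^e \cite{Le1}]\label{r.abelian}
Let $\mathcal C$ be a finite complex of finitely generated free $\Lambda$-modules. As $I$ runs over finite index sublattices of $\BZ^d$ whose shortest nonzero vector tends to infinity,
$$\limsup_I\frac{\ln|\mathrm{Tor}_\BZ H_1(\mathcal C\otimes_\Lambda\BZ[\BZ^d/I])|}{[\BZ^d:I]}=\mu(H_1(\mathcal C)).$$
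\end{theorem}

\subsection{Exchanging a piece}

\begin{lemma}\label{r.trivial}
For each finite CW-pair $(N,P)$ there is $C$ such that $\mu(H_1(N,P;E))\le C\rk E$ for all $d$ and all permutation systems $E$.
\end{lemma}

\begin{proof}
The torsion submodules of $H_1$ and $\coker\partial_2$ coincide. Their order divides a nonzero minor of $\partial_2$, of size at most $C_1\rk E$. On the unit torus the operator norm of $\partial_2$ is at most some $C_2\ge1$, where $C_1,C_2$ depend only on $(N,P)$. So the minor is bounded by $C_2^{C_1\rk E}$.
\end{proof}

\begin{lemma}\label{r.exchange}
Let $W\cup_PN$ and $W\cup_PY$ carry permutation systems, both written $E$, that agree on $W$. Suppose that $H_1(W\cup N;E)$ is a torsion module, and that the maps from $H_1(P;E_\BF)$ to $H_1(N;E_\BF)$ and to $H_1(Y;E_\BF)$ have the same kernel. Then, with coefficients in $E$,
$$\mu(H_1(W\cup Y))\ge\mu(H_1(W\cup N))-\mu(H_1(N))-\mu(H_1(N,P)).$$
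\end{lemma}

\begin{proof}
Let $K_N,K_Y\subset H_1(P;E)$ be the two kernels over $\Lambda$. By assumption they have the same saturation $K$. Write $A_N,A_Y,A$ for the quotients of $H_1(W)$ by the images of $K_N,K_Y,K$.

By excision, $A_N$ embeds in $H_1(W\cup N)$, with cokernel contained in $H_1(N,P)$. Likewise $A_Y$ embeds in $H_1(W\cup Y)$. Both $A_N$ and $A_Y$ map onto $A$ with torsion kernel, so all three modules are torsion. The kernel of $A_N\to A$ is a quotient of $K/K_N\subset H_1(N)$. Therefore
$$\mu(H_1(W\cup Y))\ge\mu(A_Y)\ge\mu(A)\ge\mu(A_N)-\mu(H_1(N)).$$
Finally, $\mu(A_N)\ge\mu(H_1(W\cup N))-\mu(H_1(N,P))$.
\end{proof}

\section{The Fuglede--Kadison determinant after surgery}\label{sec.3}
Fix a closed oriented surface $S$ of genus at least 2, and put $L=\pi_1(S)$. We construct a manifold $N$ to be inserted along $S$. Constants denoted $C$ in this section depend only on $S$ and $N$, except in Lemma \ref{r.gap}. For the Fuglede--Kadison determinant $\det_G$ we refer to \cite[Chapter 3]{Lu1}.

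\subsection{The surgery}\label{sec.N}
Choose loops $x_1,\dots,x_k$ in $S\times\{1/2\}$ that generate $L$ and meet only at the base point. Their regular neighborhood $U\subset S\times[0,1]$ is a ball with $k$ handles. Put $F=\pi_1(U)$ and $\Sigma=\partial U$, and push the $x_j$ onto $\Sigma$. Let $D_j$ be the meridian disk at the initial end of the $j$-th handle, and $m_j=\partial D_j$. The $x_j$ and $m_j$ generate $\pi_1(\Sigma)$.

Form the connected sum of $U$ with $S^1\times S^2$ inside the ball, and call the new generator $s$. Choose a framed link $\kappa_1\cup\dots\cup\kappa_k$ in which $\kappa_j$ represents $x_jsx_j^{-1}s^{-1}$, meets $D_j$ exactly twice, and misses the other disks. Let $\ell_j,u_j$ be its longitudes and meridians.

Perform the surgeries that kill $\ell_ju_j^{n_0}$, where $n_0$ is a large integer to be fixed below. Then delete a neighborhood of a further knot representing $s$ and missing all $D_j$. The result $U'$ has boundary $\Sigma\sqcup T$ with $T$ a torus. There is a natural homomorphism $\pi_1(U')\to F\times\BZ$, which kills all meridians and sends $s$ to the generator $z$ of $\BZ$. Set
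$$N=(S\times[0,1]\setminus U)\cup_\Sigma U',\qquad P=S\times\{0,1\}\subset\partial N .$$
We obtain a homomorphism $\pi_1(N)\to L\times\BZ$.

If $S$ is embedded in an oriented 3-manifold $M$, let $M[N]$ be the result of cutting along $S$ and inserting $N$. Thus $M[N]=(M\setminus U)\cup U'$, and $\pi_1(M[N])$ maps to $\pi_1(M)\times\BZ$.

\subsection{Two vanishing lemmas}
Put $z_0=2i$. If $\sigma$ is a unitary representation of $F$, let $\pi_1(U')$ act through $F\times\BZ$, with $z$ acting as the scalar $z_0$. The restriction to $\pi_1(\Sigma)$ is unitary. So for a 1-cocycle $\al$ we may define
$$\omega(\al)=\la\al\cup\al,[\Sigma]\ra$$
using the inner product of $\sigma$. This number vanishes when $\al|_\Sigma$ extends, with unitary coefficients, over a compact oriented manifold bounded by $\Sigma$.

\begin{lemma}\label{r.absorb}
If $n_0$ is large enough, then for every unitary $\sigma$ the only cocycle $\al$ on $\pi_1(U')$ with $\al(s)=0$ and $\omega(\al)=0$ is $\al=0$.
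\end{lemma}

\begin{proof}
Put $a_j=\al(x_j)$, $b_j=\al(u_j)$, $\beta_j=\al(m_j)$ and $|b|^2=\sum\|b_j\|^2$. The implied constants below depend on neither $\sigma$ nor $n_0$.

If $u$ acts trivially, then $\al(gug^{-1})=g\al(u)$ for all $g$. The meridian of $T$ commutes with an element acting as $z_0\ne1$, so $\al$ vanishes on it. The longitude $\ell_j$ is $x_jsx_j^{-1}s^{-1}$ times a fixed product of conjugates of meridians. Hence the surgery relation gives
\begin{equation}\label{eq.surg}
(1-z_0)a_j+n_0b_j=O(|b|).
\end{equation}
The knot $\kappa_j$ crosses $D_j$ once in each direction. The arc between the crossings has holonomy $x_jsx_j^{-1}$, which acts as $z_0$. Thus
\begin{equation}\label{eq.beta}
\beta_j=(1-z_0^{-1})b_j .
\end{equation}

On $\Sigma$ write $\al=\al'+\al''$, where $\al'$ is the cocycle of $F$ with $\al'(x_j)=a_j$. Then $\omega(\al')=0$, because $\al'$ extends over $U$. Also $\omega(\al'')=O(|b|^2)$, because $\al''(x_j)=0$ and $\al''(m_j)=\beta_j$. By Stokes' formula in $U$, the cup product of $\al'$ and $\al''$ is $\pm\sum\la a_j,\beta_j\ra$. The cup product is skew-Hermitian, so $\omega(\al)=0$ implies
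$$\Im\sum_j\la a_j,\beta_j\ra=O(|b|^2).$$
On the other hand, \eqref{eq.surg} and \eqref{eq.beta} give
$$\sum_j\la a_j,\beta_j\ra=-n_0\,\frac{\overline{1-z_0^{-1}}}{1-z_0}\,|b|^2+O(|b|^2)=-n_0\,\frac{4+3i}{10}\,|b|^2+O(|b|^2).$$
For large $n_0$ this forces $b=0$, and then $a_j=0$ by \eqref{eq.surg}. The group is generated by $s$, the $x_j$ and conjugates of meridians, so $\al=0$.
\end{proof}

We fix such an $n_0$. The next lemma rests on a vanishing result for $\ell^2$-cohomology that is a case of a theorem of Bourdon \cite{Bo}. We include its short proof.

\begin{lemma}\label{r.gap}
Let $S$ be an embedded quasi-Fuchsian surface in a closed oriented hyperbolic 3-manifold $M$, and let $\sigma$ be an ultrapower of the regular representation of $G=\pi_1(M)$. A cocycle $G\to\sigma$ that vanishes on $L$ is zero.
\end{lemma}

\begin{proof}
Let $W$ be $M$ cut along $S$. The cocycles in question form the space
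$$H^1(M,S;\sigma)=H^1(W,\partial W;\sigma)\cong H_2(W;\sigma).$$
Let $K$ be the fundamental group of a component of $W$. This component is aspherical and has a 2-dimensional spine. We show that the unreduced group $H^2(K;\ell^2K)$ vanishes. Then the last coboundary map of the spine is onto, so its adjoint $\partial_2$ is bounded below. The same bound holds in $\sigma$, which gives $H_2(W;\sigma)=0$.

The group $K$ is convex cocompact and is not a lattice, so its critical exponent is less than some $\delta<2$ \cite{Sul}. Let $\mathcal H\subset\BH^3$ be a closed convex $K$-invariant domain with smooth boundary and compact quotient, triangulated invariantly. Let $c$ be a square summable 2-cocycle on $\mathcal H$. Whitney's construction with a smooth invariant partition of unity gives a closed 2-form $\psi$ that integrates to $c$. At each point, $|\psi|$ is bounded by a constant times the maximum of $|c|$ on nearby triangles.

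Let $\phi_t$ be the unit speed flow towards a fixed limit point of $K$, with generator $v$. It maps $\mathcal H$ into itself for $t\geq 0$ and contracts $v^\perp$ by $e^{-t}$. So the form
$$-\int_0^\infty\phi_t^*(\iota_v\psi)\,dt$$
is a primitive of $\psi$, with norm at $x$ at most $\int_0^\infty e^{-t}|\psi(\phi_tx)|\,dt$. Integrating it over edges gives a cochain $b$ with $db=c$ and
$$|b(\gamma)|\le C\sum_{j\ge0}e^{-j}c^*(p_j(\gamma))\qquad\text{for every edge $\gamma$.}$$
Here $p_j(\gamma)$ is a vertex within distance $j+C$ of $\gamma$, and $c^*(p)$ is the maximum of $|c|$ within a fixed distance of $p$. Each vertex equals $p_j(\gamma)$ for at most $Ce^{\delta j}$ edges. Hence $\|b\|\le C\sum_je^{-j+\delta j/2}\|c\|<\infty$.
\end{proof}

\subsection{An invertible Jacobian}

\begin{proposition}\label{r.jac}
Let $M,S,G$ be as in Lemma \ref{r.gap}. There is a square matrix $B(z)$ over $\BZ[G][z^{\pm1}]$ with the following properties, in which $C$ does not depend on $M$.

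(a) $B(z)$ presents $H_1(M[N],s)$ with coefficients in any $G\times\BZ$-module. The variable $z$ occurs in at most $C$ rows, with exponents in $[-C,C]$.

(b) $B(z_0)$ is injective in every unitary representation $\sigma$ of $G$ with $H^1(M;\sigma)=0$ and no nonzero $L$-fixed vector.

(c) $B(z_0)$ is invertible over $C_r^*(G)$, and $\ln\det_GB(z_0)\ge\vol(M)/6\pi-C$.
\end{proposition}

\begin{proof}
The manifold $M\setminus U$ has Euler characteristic $1-k$. It has a spine with one vertex, $p$ edges including the $x_j$ and $m_j$, and $p-k$ faces. Let $A$ be the matrix of Fox derivatives of these faces.

The manifold $U'$ is obtained from a collar of $\Sigma$ by attaching $q$ one-handles and $q+k-1$ two-handles, and we may take $s$ to be one of the $q$ new generators. Let $R$ be the Fox matrix of these two-handles with the column of $s$ deleted. It depends only on $N$ and involves only the \emph{local} columns, namely those of the $x_j$, the $m_j$ and the other $q-1$ new generators.

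Extend $A$ by $q-1$ zero columns, and let $B$ consist of the rows of $A$ followed by those of $R$. This is a square matrix of size $p+q-1$, and (a) holds.

An element of the kernel of $B(z_0)$ in a unitary representation is a cocycle $\al$ on $\pi_1(M[N])$ with $\al(s)=0$. We have $\omega(\al)=0$, since $\Sigma$ bounds $M\setminus U$. By Lemma \ref{r.absorb}, $\al$ vanishes on $\pi_1(U')$. So it is a cocycle on $G$ that vanishes on $L$. Under the hypotheses of (b), it is the coboundary of an $L$-fixed vector, hence zero.

If $B(z_0)$ were not bounded below on $\ell^2(G)^{p+q-1}$, it would have a kernel in an ultrapower, contradicting Lemma \ref{r.gap}. As $C^*_r(G)$ has a faithful trace, $B(z_0)$ is invertible.

It remains to bound the determinant. Write $\al_{\rm loc}$ for the local coordinates of a vector $\al$. We claim that, in every unitary representation,
\begin{equation}\label{eq.apriori}
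A\al=0\quad\Longrightarrow\quad\|\al_{\rm loc}\|\le C\|R(z_0)\al\| .
\end{equation}
Indeed, if $A\al=0$, then $\al_{\rm loc}$ restricts to a cocycle on $\Sigma$ with $\omega=0$. If no constant worked for all $M$ and all representations, an ultraproduct of normalized counterexamples would contradict Lemma \ref{r.absorb}.

Let $B_0$ be obtained from $B$ by replacing $R$ with the $q+k-1$ unit rows that select $m_1,\dots,m_{k-1}$, $x_k$ and the $q-1$ new generators. Adding the faces $m_1,\dots,m_{k-1}$ to our spine gives a spine of the exterior of the knot $x_k$ in $M$. So $\det_GB_0$ is the determinant of the Fox matrix of that spine with the column of $x_k$ deleted.

As $x_k$ has infinite order, $\det_G(1-x_k)=1$, and the solid torus about $x_k$ and its boundary contribute nothing to $L^2$-torsion. Hence $B_0$ is injective and $-\ln\det_GB_0$ is the $L^2$-torsion of $M$; compare \cite[Theorem 4.9]{Lu1}. By \cite[Theorem 4.3]{Lu1},
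$$\ln{\det}_GB_0=\vol(M)/6\pi .$$
Finally,
$$B_0B(z_0)^{-1}=\begin{pmatrix}I&0\\ *&Q\end{pmatrix},$$
where $Q$ has size $q+k-1$, and $\|Q\|\le C$ by \eqref{eq.apriori}. So $\det_GB_0\le C^{q+k-1}\det_GB(z_0)$.
\end{proof}

\subsection{Lower limit of Mahler measures}
Let $\lambda$ denote the regular representation. An \emph{approximation} of a countable group $G$ is a sequence of finite $G$-sets $\Omega_\nu$ with invariant subspaces $\rho_\nu\subset\BQ[\Omega_\nu]$ such that
$$\frac{\dim\rho_\nu}{|\Omega_\nu|}\to1,\qquad\limsup_{\nu\to\infty}\|\rho_\nu(a)\|\le\|\lambda(a)\|\quad\text{for all }a\in\BC[G].$$
The second condition gives a $*$-homomorphism from $C_r^*(G)$ to the algebra of bounded matrix sequences modulo null sequences. So it also holds for matrices over $\BC[G]$. An approximation restricts to an approximation of any subgroup.

\begin{theorem}\label{r.approx}
A group with a finite index subgroup that embeds in a finitely generated right-angled Artin group has an approximation.
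\end{theorem}

The proof is in Appendix \ref{app.A}. From now on the lattice is $\BZ^d\times\BZ$, with variables $y=(y_1,\dots,y_d)$ and $z$.

\begin{proposition}\label{r.lower}
Let $M,S,G$ be as in Lemma \ref{r.gap}, and let $(\Omega_\nu,\rho_\nu)$ approximate $G$. Let $\Theta$ be a $G$-set with a commuting free action of $\BZ^d$ having finitely many orbits, and put $E_\nu=\BZ[\Omega_\nu\times\Theta\times\BZ]$. Suppose that all orbits of $x_1$ on $\Theta$ are infinite, and that $H_*(M;E_{\nu,\BF})=0$ for all $\nu$. Then $H_1(M[N];E_\nu)$ is a torsion module, and
$$\liminf_{\nu\to\infty}\frac{\mu(H_1(M[N];E_\nu))}{\rk E_\nu}\ge\frac{\vol(M)}{6\pi}-C .$$
\end{proposition}

\begin{proof}
Specializing $\BZ[\Theta]$ at a point $y$ of the unit torus gives a finite-dimensional unitary representation $\tau_y$ of $G$. Let $\Delta_\nu(y,z)$ be the determinant of $B(z)$ in $\BC[\Omega_\nu]\otimes\tau_y$. For generic $y$, Proposition \ref{r.jac}(b) applies. So $\Delta_\nu\ne0$.

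Up to inverting the variables, $\Delta_\nu$ is the order of $H_1(M[N],s;E_\nu)$. For the loop $s$, the module $H_1$ vanishes and $H_0$ is killed by $1-z$. Hence $H_1(M[N];E_\nu)$ is torsion and has measure $\mu(\Delta_\nu)$.

The subspace $\rho_\nu$ and its orthogonal complement both contain invariant lattices. So $\Delta_\nu$ is a product of two integral Laurent polynomials. If $\Delta'_\nu$ is the factor belonging to $\rho_\nu$, then $\mu(\Delta_\nu)\ge\mu(\Delta_\nu')$.

We claim that, uniformly in $y$,
\begin{equation}\label{eq.conv}
\frac{\ln|\Delta'_\nu(y,z_0)|}{\dim(\rho_\nu\otimes\tau_y)}\longrightarrow\ln{\det}_GB(z_0).
\end{equation}
By compactness it suffices to check this along convergent sequences $y_\nu\to y$. Since $\lambda\otimes\tau_y$ is a multiple of $\lambda$, the norm condition holds for $\rho_\nu\otimes\tau_{y_\nu}$. By Proposition \ref{r.jac}(c), the singular values of $B(z_0)$ in these representations eventually lie in a fixed compact subset of $(0,\infty)$. Every limit of their normalized traces is a trace on $C^*_r(G)$, and this algebra has only one tracial state \cite{dlH}. Approximating the logarithm by polynomials proves \eqref{eq.conv}.

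For every $\xi\in\BC$ we have $|z_0-\xi|\le3\max(1,|\xi|)$. By Jensen's formula, a Laurent polynomial $f(z)$ with exponents in $[-a,a]$ therefore satisfies
$$\mu(f)\ge\ln|f(z_0)|-2a\ln3 .$$
Apply this to $\Delta_\nu'(y,\cdot)$, for which $a\le C\rk E_\nu$ by Proposition \ref{r.jac}(a), and integrate over $y$. The result now follows from \eqref{eq.conv} and Proposition \ref{r.jac}(c).
\end{proof}

\section{Reproducing the surgery in a finite covering}\label{sec.4}
Here we replace $N$ by a piece of a covering of $X$ that has the same effect on twisted homology. Throughout, $V$ is a hyperbolic piece of $X$.

\subsection{Retractions and nearly geodesic surfaces}
Say that $X$ has the \emph{retraction property} if each convex cocompact subgroup of the group of each hyperbolic piece is a retract of a finite index subgroup of $\Pi$. Such subgroups are then separable, because $\Pi$ is residually finite. The property passes to finite coverings.

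\begin{proposition}\label{r.retract}
Some finite covering of $X$ has the retraction property.
\end{proposition}

This follows from virtual specialness; see Appendix \ref{app.B}.

Normalize a loxodromic $w$ as $\zeta\mapsto e^l\zeta$, with $\Re l>0$ and $|\Im l|\le\pi$. For $0<b<\pi$, its \emph{lens} of direction $a$ and width $b$ is the closed $w$-invariant disk
$$D(a,b)=\{\exp(ia'+tl):|a'-a|\le b,\ t\in\BR\}\cup\{0,\infty\}.$$

\begin{theorem}[Kahn--Markovic \cite{KM}, Kahn--Wright \cite{KW}]\label{r.KW}
For each small $b>0$ there is $\epsilon>0$ with the following property. Let $\mathcal K\subset V$ be compact, and let $R$ be a sufficiently large integer. Suppose that $w\in\pi_1(V)$ has $|l-2R|<\epsilon$ and that its closed geodesic lies in $\mathcal K$. Then for every $a$ there is a closed quasi-Fuchsian surface subgroup of $\pi_1(V)$ that contains $w$ as a simple closed curve, and whose limit circle consists of one arc in $D(a,b)$ and one in $D(a+\pi,b)$.
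\end{theorem}

This is what their construction gives, rather than their headline statement, so we indicate where it comes from.
\begin{itemize}
\item The feet of the good pants with cuff $w$ are equidistributed \cite[\S3]{KW}. Hence one of these pants has a foot close to the direction $a$.
\item Every good pants with a cuff below the cutoff height, a multiple of $\ln R$, occurs in a closed good assembly \cite[\S5]{KW}. For closed $V$ there is no cutoff \cite{KM}.
\item The local-to-global theorem \cite[\S2 and Appendix]{KW} maps the framed cuffs of a Fuchsian assembly to those of the good one. This map is a uniform quasi-isometric embedding, and for small $\epsilon$ it is arbitrarily close to an isometry on balls of any prescribed radius. Along $w$, the framing passes through the foot and turns at the constant rate $\Im l/\Re l$.
\end{itemize}
Seen from any point of the axis of $w$, the limit circle is therefore close to the round circle determined by the frame at that point. This is the assertion about lenses.

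We also use the Klein--Maskit combination theorems \cite[Chapter VII]{Ma}. For a convex cocompact group $H$ with domain of discontinuity $\mathcal O(H)$, put $Z_H=(\BH^3\cup\mathcal O(H))/H$. Adjoining an element that pairs two small disks of $\mathcal O(H)$ attaches a one-handle to $Z_H$.

Suppose next that $H_1,H_2$ share a loxodromic $w$, and that $D_1,D_2$ are complementary lenses. Suppose that $D_j$ is precisely invariant under $\la w\ra$ in $H_j$ and lies in $\mathcal O(H_j)$ apart from its tips. Then $H_1$ and $H_2$ generate a convex cocompact group $H_1*_{\la w\ra}H_2$. Its manifold is obtained by gluing $Z_{H_1}$ and $Z_{H_2}$ along the annuli given by the lenses.

\subsection{A substitute for a two-handle}
We consider permutation systems $E=\BZ[\Omega\times\BZ]$ of $L\times\BZ$, where $\Omega$ is an $L\times\BZ^d$-set and the factor $\BZ$ acts by the variable $z$.

\begin{lemma}\label{r.handle}
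Let $H\le\pi_1(V)$ be convex cocompact, and let $\theta:H\to L\times\BZ$ be a homomorphism. Let $c$ be a smooth simple closed curve on $\partial Z_H$ with $\theta(c)=1$, and let $\mathcal A$ be an annular neighborhood of $c$. Then there are a convex cocompact group $H\le H'\le\pi_1(V)$ and an extension of $\theta$ to $H'$ such that:

(a) $Z_{H'}$ is obtained by attaching a compact manifold $J$ to $Z_H$ along a subset of $\mathcal A$;

(b) for every $E$ as above and every $v\in E$, the cycle $c\otimes v$ is zero in $H_1(\mathcal A\cup J;E_\BF)$.
\end{lemma}

\begin{proof}
Put $b=1/100$, and let $\epsilon$ be given by Theorem \ref{r.KW}.

\emph{Step 1: we write $c$ as a product of curves to which Theorem \ref{r.KW} applies.}
Lift $c$ to $\mathcal O(H)$, with holonomy $h$. Choose an odd number $r\ge3$ and consecutive points $p_0,\dots,p_r=hp_0$ on the lift. Join $p_j$ to $p_{j+1}$ by a circular arc $A_j$. We take the subdivision so fine that these arcs approximate $c$ in the $C^1$ sense, with corners much smaller than $\epsilon$. The circular bigons of half-angle $3b$ about the $A_j$ then project into $\mathcal A$ and meet only at their tips.

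On an auxiliary copy of the sphere, divide a round circle into arcs $A_j'$ by evenly spaced points $q_0,\dots,q_r=q_0$, and thicken these arcs to bigons in the same way. Take M\"obius coordinates $\xi_j$ centered at $p_j$ and $\eta_j$ centered at $q_j$, in which the two oriented curves are tangent to the positive real direction.

By mixing of the frame flow, there are $t_0,\dots,t_{r-1}\in\pi_1(V)$ of the form
$$\xi_j=p_j'+\frac{\lambda_j}{\eta_j-q_j'} .$$
Here $p'_j$, $q'_j$ and $\arg\lambda_j$ are as small as we wish, and $-\ln|\lambda_j|$ is arbitrarily large and as close as we wish to any prescribed class modulo 2.

Once these tolerances are fixed, the corresponding geodesic segments can be kept in a compact subset of $V$ independent of $|\lambda_j|$. To arrange this, follow a fixed connection to a closed geodesic and wind around it many times. Then leave by one of finitely many connections, chosen to correct the angle and the length modulo 2.

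Move the vertices, and with them the arcs and bigons, to the points $p_j',q_j'$. Put $t_r=ht_0$ and $w_j=t_{j+1}t_j^{-1}$, so that
$$h=w_{r-1}\cdots w_0 .$$
As the $\lambda_j$ tend to zero, the fixed points of $w_j$ tend to the ends of $A_j$. Up to a small error, its translation length is
$$-\ln|\lambda_j|-\ln|\lambda_{j+1}|+c_j ,$$
where indices are taken modulo $r$ and $c_j$ depends only on the arcs and the coordinates. Its rotation angle is bounded by a small error plus a constant times the corner angles. Since $r$ is odd, we can choose the classes modulo 2 so that all these lengths are close to even integers. Thus Theorem \ref{r.KW} applies to every $w_j$.

The element $t_j$ maps the outside of the circle of radius $|\lambda_j|^{1/2}$ about $q_j'$ onto the inside of the circle of the same radius about $p_j'$. So $H$ and $w_0,\dots,w_{r-2}$ generate their free product $H_1$. The manifold $Z_{H_1}$ is obtained by joining a ball to $Z_H$ with $r$ one-handles attached along $c$.

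Up to a small angle, $t_j$ matches the forward directions at $q_j'$ and $p_j'$, and likewise the backward ones. Hence the bigons about $A_j$ and $A_j'$, truncated at these circles, join up to an annulus on $\partial Z_{H_1}$ with holonomy $w_j$. These $r$ annuli are disjoint.

In a suitable normalization, the $w_j$-invariant lift of the $j$-th annulus contains the lens $D(0,2b)$ of $w_j$, apart from its tips. Each $w_j$ generates a free factor of $H_1$, so this lens is precisely invariant under $\la w_j\ra$.

Since $\theta(h)=1$, we may extend $\theta$ by $\theta(w_j)=1$. Then $c\otimes v=\sum_jw_j\otimes v$ in homology.

\emph{Step 2: we kill each $w=w_j$ in turn.}
Theorem \ref{r.KW} gives surface groups $\Phi$ and $\Psi$ containing $w$, for the directions $a=0$ and $a=\pi/2$. By \cite{Sc} we may replace them by finite index subgroups in which $w$ is a nonseparating simple curve with an arbitrarily wide collar.

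Cut the surface of $\Phi$ along $w$. Let $\Phi_0$ be the group of the resulting surface, placed so that $w$ is a boundary element and the limit set lies in $D(0,b)$. Its other boundary element is $w'=gwg^{-1}$ for some $g\in\Phi$, and its limit set also lies in $gD(\pi,b)$. Let $D$ and $D'$ be the closed complements of $D(0,2b)$ and $D(\pi,2b)$.

For wide collars, $D$ and $gD'$ give disjoint embedded annuli on $\partial Z_{\Phi_0}$. To see this, conjugate $\Phi$ quasiconformally to a Fuchsian group and project orthogonally to its invariant plane. Each of the two lenses projects into a bounded neighborhood of the half-plane behind the corresponding boundary geodesic. The bound is unchanged on passing to a finite index subgroup, while a wide collar makes all the translates of these half-planes far apart.

Similarly, $D(\pi,2b)$ is precisely invariant in $\Psi$. It meets the limit circle of $\Psi$ only at its tips, so it projects into a bounded neighborhood of the axis of $w$.

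We can therefore form $\Phi_0*_{\la w'\ra}g\Psi g^{-1}$, and then amalgamate this group with the current one along $\la w\ra$, using $D$ and $D(0,2b)$. The lenses of the other $w_j$ are unaffected.

Extend $\theta$ trivially on $\Phi_0$. On $g\Psi g^{-1}$, let $\theta$ be the intersection number with $w'$, with values in the factor $\BZ$. The surface of $\Phi_0$ makes $w\otimes v$ homologous to $w'\otimes v$. The surface of $g\Psi g^{-1}$, cut along $w'$, gives $(1-z)\,w'\otimes v=0$. So $w\otimes v$ vanishes over $\BF$.
\end{proof}

\subsection{The inserted piece}

\begin{proposition}\label{r.piece}
Suppose $X$ has the retraction property, and let $L=\pi_1(S)\le\pi_1(V)$ be a closed quasi-Fuchsian surface subgroup. There are a finite covering $X^\sharp$ of $X$, an embedding of $S$ in a piece over $V$ that induces the inclusion of $L$, and a homomorphism $\theta:\pi_1(X^\sharp)\to L\times\BZ$ extending the inclusion of $L$, with the following property.

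Let $Y$ be $X^\sharp$ cut along $S$. For every $E$ as above, the maps from $H_1(P;E_\BF)$ to $H_1(N;E_\BF)$ and to $H_1(Y;E_\BF)$ have the same kernel.
\end{proposition}

\begin{proof}
Let $\widehat N$ be $N$ with the two copies of $S$ identified. The projection $S\times S^1\to S$ and the map $\pi_1(U')\to F\times\BZ$ define $\theta:\pi_1(\widehat N)\to L\times\BZ$.

As $\widehat N$ is connected and has nonempty boundary, it is obtained from a product neighborhood of $S$ by attaching one-handles and then two-handles along disjoint curves $c_j$. The product neighborhood is $Z_L$. Pairs of fixed points of loxodromics are dense, so the one-handles can be realized by elements of $\pi_1(V)$. This gives a convex cocompact group $H_0$, to which $\theta$ pulls back.

Apply Lemma \ref{r.handle} to each $c_j$, using disjoint annuli. We obtain a convex cocompact group $H$ with $S\subset Z_{H_0}\subset Z_H$, and an extension of $\theta$ to $H$.

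By the retraction property and Scott's criterion \cite{Sc}, a compact core of $\BH^3/H$, which we identify with $Z_H$, embeds in a finite covering $X^\sharp$ whose group retracts onto $H$. Compose the retraction with $\theta$.

Let $Z_0$ be $Z_{H_0}$ cut along $S$. The kernel of $H_1(Z_0;E_\BF)\to H_1(N;E_\BF)$ is spanned by the classes $c_j\otimes v$, and these vanish in $Y$. So the kernel for $N$ is contained in the kernel for $Y$.

The system $E_\BF$ has a nondegenerate Hermitian form for the involution that inverts the variables. By Poincar\'e--Lefschetz duality, the kernel for $Y$ is isotropic in $H_1(P;E_\BF)$. The kernel for $N$ is Lagrangian, because the only other boundary component $T$ of $N$ is acyclic over $\BF$. Hence the kernels are equal.
\end{proof}

\section{Proofs of the main results}\label{sec.5}

\subsection{Filling the tori}\label{sec.fill}
Theorem \ref{thm.1} is trivial when $\vol(X)=0$, and it suffices to prove it for a finite covering of $X$. So we assume that $\vol(X)>0$ and that $X$ has the retraction property. We may also assume that every Seifert piece is the product of a circle with an orientable surface of positive genus; see \cite{AFW}.

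Let $V_i$ be the hyperbolic pieces. On each torus bounding some $V_i$ choose one slope, namely the fiber if a Seifert piece lies on the other side, and any slope otherwise. For an integer $n$, let $\varphi:\Pi\to\tP$ be the quotient by the $n$-th powers of these slopes and of all Seifert fibers. Let $O_i$ be the closed orbifold obtained by filling $V_i$ along its slopes with cone angle $2\pi/n$.

By Thurston's Dehn filling theorem, $O_i$ is hyperbolic for large $n$, and its volume and holonomy converge to those of $V_i$. If $X$ is closed and hyperbolic, then simply $\tP=\Pi$.

\begin{lemma}\label{r.fill}
For large $n$ the group $\tP$ is hyperbolic and virtually compact special, and $\varphi(\pi_1(V_i))=\pi_1(O_i)$ is a quasiconvex subgroup.
\end{lemma}

\begin{proof}
The JSJ splitting descends to a splitting of $\tP$. The group of $V_i$ becomes $\pi_1(O_i)$. The group of a Seifert piece becomes the product of $\BZ/n$ with the group of a hyperbolic 2-orbifold, in which each boundary circle facing another Seifert piece is capped off by a cone point.

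The group of a torus between two Seifert pieces becomes the finite quotient of $\BZ^2$ by $n$ times the two fibers. The other edge groups become $\BZ\times\BZ/n$. All edge groups inject, and the infinite ones form an almost malnormal family in each vertex group.

So $\tP$ is hyperbolic with quasiconvex vertex groups \cite{BF}. The vertex groups are virtually compact special \cite{Ag}, and hence so is $\tP$ by Wise's quasiconvex hierarchy theorem \cite{Wi}.
\end{proof}

Consequently, every quasiconvex subgroup of $\tP$ is separable, and has a finite index subgroup that is a retract of a finite index subgroup of $\tP$ \cite{HW}. Moreover, Theorem \ref{r.approx} applies to $\tP$.

\subsection{Proof of Theorem \ref{thm.1}}

\emph{Step 1: the fixed data.}
Choose a closed quasi-Fuchsian surface subgroup $L_i\le\pi_1(V_i)$ for each $i$ \cite{KM,KW}. Section \ref{sec.N} and Proposition \ref{r.piece} provide $S_i$, $N_i$, $X_i^\sharp$ and $Y_i$. From now on $C$ depends only on these data.

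By separability, the immersed surface $S_i\to V_i$ lifts to an embedding in some finite covering $V_i^0$. Take $n$ large, and so divisible that $\pi_1(V_i^0)$ contains the kernel of $\pi_1(V_i)\to\pi_1(O_i)$. Then $\sum\vol(O_i)$ is as close as we wish to $\vol(X)$. Since quasi-Fuchsian representations form an open set, $L_i$ embeds in $\pi_1(O_i)$ as a quasi-Fuchsian subgroup.

\emph{Step 2: large coverings containing the surfaces.}
There are torsion-free subgroups $G_i$ with $L_i\le G_i\le\varphi(\pi_1(V_i^0))$ and with arbitrarily large finite index $e_i$ in $\pi_1(O_i)$. Indeed, all finite index subgroups of $L_i$ are separable. So the closure of $L_i$ in the profinite completion of $\pi_1(O_i)$ is the profinite completion of a surface group, which is torsion-free. There are finitely many conjugacy classes of torsion elements in $\pi_1(O_i)$. By compactness, $L_iK$ is therefore torsion-free for every sufficiently deep normal subgroup $K$ of finite index.

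The closed manifold $M_i=\BH^3/G_i$ has volume $e_i\vol(O_i)$. It is a Dehn filling of a covering $V_i'\to V_i$ of degree $e_i$, and $S_i$ is embedded in $V_i'$.

\emph{Step 3: an abelian covering.}
By \cite{Ag}, $G_i$ has a finite index subgroup $K_i$ with a homomorphism $f_i:K_i\to\BZ$ induced by a fibration over the circle. For a normal subgroup $\tP_0\le\tP$ of finite index, let $\tP_1$ be the kernel of its maximal free abelian quotient $\BZ^d$, and put $\Theta=\tP/\tP_1$.

By the separability and retraction properties of $\tP$, we can choose $\tP_0$ so that for all $i$:
\begin{enumerate}
\item[(i)] $\tP_0\cap\pi_1(O_i)\le K_i$ and $\tP_1\cap\pi_1(O_i)\le\ker f_i$;
\item[(ii)] the element $x_1\in L_i$ and the cores of the filling tori of $M_i$ have infinite order in $\Theta$.
\end{enumerate}

Let $(\Omega_\nu,\rho_\nu)$ approximate $\tP$. Let $\widehat X_\nu$ be the covering of $X$ given by the $\Pi$-set $\Omega_\nu\times\Theta\times\BZ$, where $\Pi$ acts trivially on $\BZ$. The lattice $\BZ^d\times\BZ$ acts freely on it by right multiplication, and the quotient has degree $D_\nu=|\Omega_\nu|\,[\tP:\tP_0]$ over $X$.

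By (i), there is a $\pi_1(O_i)$-equivariant map $\tP/\tP_0\to\pi_1(O_i)/G_i$. Let $\Theta_i\subset\Theta$ be the preimage of the trivial coset. The part of $\widehat X_\nu$ over $V_i$ is then the covering of $V_i'$ described by
$$E_{i,\nu}=\BZ[\Omega_\nu\times\Theta_i\times\BZ],\qquad\rk E_{i,\nu}=D_\nu/e_i .$$

This system extends over $M_i$. By (i), each component of the corresponding finite covering of $M_i$ is fibered, and its fibered class factors through the $\BZ^d$-holonomy. So its chain complex has a one-variable specialization that is acyclic over $\BQ(t)$, and is therefore acyclic over $\BF$. Together with (ii), this verifies the hypotheses of Proposition \ref{r.lower} for $M_i$.

\emph{Step 4: inserting the pieces.}
Cut $\widehat X_\nu$ along the preimage of each $S_i\subset V_i'$. Insert the covering of $Y_i$ described by $E_{i,\nu}$ through $\theta:\pi_1(X_i^\sharp)\to L_i\times\BZ$. The coverings of $S_i$ on the two sides agree, so the result $\widehat X'_\nu$ is again a covering of $X$, with a free action of $\BZ^d\times\BZ$. Its quotient has degree
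\begin{equation}\label{eq.deg}
D_\nu'=D_\nu\Big(1+\sum_i\frac{\deg(X_i^\sharp\to X)}{e_i}\Big).
\end{equation}

We estimate $\mu(H_1(\widehat X_\nu'))$. By (ii), the filling solid tori of $M_i$ and their boundaries are acyclic over $\BF$. So $H_1(V_i'[N_i];E_{i,\nu})$ is a torsion module, and it maps onto $H_1(M_i[N_i];E_{i,\nu})$. Proposition \ref{r.piece} allows us to apply Lemma \ref{r.exchange}. With Lemma \ref{r.trivial} and Proposition \ref{r.lower}, it gives for large $\nu$
\begin{equation}\label{eq.piece}
\mu\big(H_1(V_i'[Y_i];E_{i,\nu})\big)\ge\frac{D_\nu}{e_i}\Big(\frac{e_i\vol(O_i)}{6\pi}-C\Big).
\end{equation}
Here $V_i'[Y_i]$ is $V_i'$ with $Y_i$ inserted along $S_i$.

The space $\widehat X_\nu'$ is assembled from these coverings of the $V_i'[Y_i]$ and from coverings of Seifert pieces, glued along preimages of the tori $\partial V_i$. By (ii), those preimages are unions of annuli and planes. Their first homology is a sum of modules $\Lambda/(1-y^a)$ with $a\ne0$, and so has measure zero.

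The Mayer--Vietoris sequence, \eqref{eq.mu} and \eqref{eq.piece} now give
\begin{equation}\label{eq.total}
\mu(H_1(\widehat X_\nu'))\ge D_\nu\Big(\sum_i\frac{\vol(O_i)}{6\pi}-\sum_i\frac C{e_i}\Big).
\end{equation}

\emph{Step 5: conclusion.}
Choose $n$ large, then the $e_i$, then $\nu$. By \eqref{eq.deg} and \eqref{eq.total}, we can arrange that
$$\mu(H_1(\widehat X_\nu'))/D_\nu'>\vol(X)/6\pi-\ve .$$
By Theorem \ref{r.abelian}, some finite quotient covering $\widehat X_\nu'/I$ of $X$ has logarithmic torsion greater than $\vol(X)/6\pi-\ve$ times its degree. Both quantities are additive over components, so one component has the same property. \qed

\subsection{Proof of Theorem \ref{thm.2} and Corollary \ref{cor.3}}
Let $\Pi_k$ be the intersection of all subgroups of $\Pi$ of index at most $k$, and put $\Gamma_0=\Pi$. Apply Theorem \ref{thm.1} to the covering belonging to $\Gamma_{k-1}\cap\Pi_k$. Volume is multiplicative under coverings, so we obtain $\Gamma_k\le\Gamma_{k-1}\cap\Pi_k$ with
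$$\frac{\ln t_1(\Gamma_k)}{[\Pi:\Gamma_k]}\ge\frac{\vol(X)}{6\pi}-\frac1k .$$
The $\Pi_k$ are normal and have trivial intersection. Hence any $g\ne1$ eventually fixes no coset of $\Gamma_k$. So $\Gamma_k\totr1$, and \eqref{eq.Le} completes the proof of Theorem \ref{thm.2}.

Suppose that $\Pi'=\pi_1(X')$ has the same profinite completion as $\Pi$. Then $\Gamma_k$ corresponds to a subgroup $\Gamma_k'\le\Pi_k'$ with the same index and an isomorphic abelianization. As $\Gamma_k'\totr1$, inequality \eqref{eq.Le} gives $\vol(X)\le\vol(X')$. Corollary \ref{cor.3} follows by symmetry. \qed

\appendix

\section{Proof of Theorem \ref{r.approx}}\label{app.A}
Strong convergence for right-angled Artin groups is due to Magee and Thomas \cite{MT}, and \cite{GKMP} obtains it with finite images. We need in addition that the representations fill almost all of a permutation representation, so we give a proof along their lines.

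The existence of an approximation passes to subgroups by restriction, and to finite index overgroups by induction. A free group $F$ of finite rank has an approximation by Bordenave and Collins \cite{BC}, with $\rho_\nu$ the subspace of vectors of sum zero.

If $K$ has an approximation, so does $K\times F$. Indeed, exactness of $C_r^*(F)$ gives
$$\limsup_\nu\|(\rho_\nu\otimes\lambda_F)(a)\|\le\|\lambda(a)\| .$$
For fixed $\nu$ we then approximate $\lambda_F$, and take a diagonal sequence.

Now use induction on the number of generators of a right-angled Artin group $G$. Write
$$G=K*_H(H\times\BZ)=F(K/H)\rtimes K .$$
Here $K$ has one generator fewer, $H$ is a retract of $K$, and $F(K/H)$ is the free group on the set $K/H$. Choose decreasing finite index subgroups $H_j\le K$ with intersection $H$.

The quotient $G_j=F(K/H_j)\rtimes K$ of $G$ is virtually the product of a free group and a subgroup of $K$. So it has an approximation. Let $\lambda_j$ be its regular representation. By a diagonal argument, it suffices to show that
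\begin{equation}\label{eq.strong}
\limsup_j\|\lambda_j(a)\|\le\|\lambda(a)\|\qquad(a\in\BC[G]).
\end{equation}

We use Haagerup's decomposition into creation and annihilation operators. For a reduced word $u$, let $c_u$ send the basis vector $w\gamma$, with $w$ reduced and $\gamma\in K$, to $uw\gamma$ if $uw$ is reduced as written, and to $0$ otherwise. The $c_u$ with $|u|=p$ are partial isometries with orthogonal ranges.

Suppose that the words occurring in $a$ have length at most $r$. Sorting by the amount of cancellation gives
$$\lambda(a)=\sum_{p+q\le r}\ \sum_{|u|=p,\,|v|=q}c_u\,\lambda(m^{pq}_{uv})\,c_v^*,\qquad m^{pq}_{uv}=\sum_\gamma a(u\gamma v^{-1})\,\gamma\in\BC[K].$$
The last sum is over those $\gamma\in K$ for which the word $u\cdot\gamma(v)^{-1}$ is reduced.

Only finitely many letters are involved, and for large $j$ they remain distinct in $K/H_j$. The same formula then holds for $\lambda_j(a)$, with the same matrices $m^{pq}$. Hence $\|\lambda_j(a)\|\le\sum_{p,q}\|m^{pq}\|$, where the norms are taken over $C^*_r(K)$.

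If we drop the restriction on $\gamma$, we get a compression of $\lambda(a)$. For $p=0$ or $q=0$, this compression is $m^{pq}$. Otherwise, label the basis vector $v\gamma$ by $\gamma^{-1}$ applied to the last letter of $v$. The omitted terms are exactly the matrix entries between vectors with equal labels, so they form a block diagonal part of the compression. Thus $\|m^{pq}\|\le2\|\lambda(a)\|$.

We conclude that $\|\lambda_j(a)\|\le2(r+1)^2\|\lambda(a)\|$ for large $j$. Applying this to high powers of $a^*a$ and taking roots proves \eqref{eq.strong}. \qed

\section{Proof of Proposition \ref{r.retract}}\label{app.B}
If $X$ is hyperbolic, pass to a covering with compact special fundamental group \cite{Ag,Wi} and apply \cite[Theorem 5.8]{CDW}. If $X$ has no hyperbolic piece, there is nothing to prove.

Otherwise we use the cubulation of Przytycki and Wise \cite[\S2]{PW}. The group $\Pi$ is hyperbolic relative to the groups of its graph manifold blocks, including tori. It acts freely on the cube complex dual to the lifts of finitely many immersed surfaces, and these walls have relatively quasiconvex stabilizers. After passing to a finite covering of $X$, the quotient complex is special.

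Let $H$ be a convex cocompact subgroup of a hyperbolic piece. By canonical completion and retraction \cite{HW}, it suffices to show that $H$ acts cocompactly on the convex hull of an orbit $Hx$. We follow Sageev's argument; compare \cite{SW}.

The walls of this hull are those that separate $Hx$. They form finitely many $H$-orbits and pass uniformly close to $Hx$. Suppose two of them cross. Consider a triangle of relative geodesics, with one vertex near the crossing and the other two at points of $Hx$ near the respective walls.

The group $H$ is relatively quasiconvex and has no parabolics. So the vertices of the side joining these two points stay near $Hx$, and consecutive ones are a bounded word distance apart. By \cite[Theorem 3.26]{Os}, each of these vertices is within bounded word distance of a vertex of another side, hence of one of the two walls. So some point of $Hx$ is within a uniform distance $\delta$ of both walls.

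For each wall, the points of $Hx$ within distance $\delta$ of it form a quasiconvex subset of the hyperbolic group $H$, with a uniform constant. For a family of pairwise crossing walls, these subsets pairwise intersect. By the coarse Helly property, they all meet a ball of uniformly bounded radius.

There are therefore finitely many such families modulo $H$. Hence the hull has finitely many $H$-orbits of maximal cubes. \qed

\begin{thebibliography}{GKMP}

\bibitem[Ag]{Ag} I. Agol, \emph{The virtual Haken conjecture}, with an appendix by I. Agol, D. Groves and J. Manning, Doc. Math. 18 (2013).

\bibitem[AF]{AF} D. Ascari and J. Fruchter, \emph{Homological torsion growth in non-normal chains of graphs of free groups}, arXiv:2509.15075.

\bibitem[AFW]{AFW} M. Aschenbrenner, S. Friedl and H. Wilton, \emph{3-manifold groups}, EMS, 2015.

\bibitem[BV]{BV} N. Bergeron and A. Venkatesh, \emph{The asymptotic growth of torsion homology for arithmetic groups}, J. Inst. Math. Jussieu 12 (2013).

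\bibitem[BF]{BF} M. Bestvina and M. Feighn, \emph{A combination theorem for negatively curved groups}, J. Differential Geom. 35 (1992).

\bibitem[BC]{BC} C. Bordenave and B. Collins, \emph{Eigenvalues of random lifts and polynomials of random permutation matrices}, Ann. of Math. 190 (2019).

\bibitem[Bo]{Bo} M. Bourdon, \emph{Une caract\'erisation alg\'ebrique des hom\'eomorphismes quasi-M\"obius}, Ann. Acad. Sci. Fenn. Math. 32 (2007).

\bibitem[CDW]{CDW} E. Chesebro, J. DeBlois and H. Wilton, \emph{Some virtually special hyperbolic 3-manifold groups}, Comment. Math. Helv. 87 (2012).

\bibitem[CG]{CG} M. Chu and D. Groves, \emph{Prescribed virtual homological torsion of 3-manifolds}, arXiv:2010.04271.

\bibitem[GKMP]{GKMP} D. Gao, S. Kunnawalkam Elayavalli, A. Manzoor and G. Patchell, \emph{A new source of purely finite matricial fields}, arXiv:2603.24502.

\bibitem[Gu]{Guo} Q. Guo, \emph{Cofinal towers with vanishing homology torsion}, arXiv:2608.06601.

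\bibitem[HW]{HW} F. Haglund and D. Wise, \emph{Special cube complexes}, Geom. Funct. Anal. 17 (2008).

\bibitem[Ha]{dlH} P. de la Harpe, \emph{On simplicity of reduced $C^*$-algebras of groups}, Bull. Lond. Math. Soc. 39 (2007).

\bibitem[He]{He} M. Herman, \emph{Une m\'ethode pour minorer les exposants de Lyapounov et quelques exemples montrant le caract\`ere local d'un th\'eor\`eme d'Arnold et de Moser sur le tore de dimension 2}, Comment. Math. Helv. 58 (1983).

\bibitem[KM]{KM} J. Kahn and V. Markovic, \emph{Immersing almost geodesic surfaces in a closed hyperbolic three manifold}, Ann. of Math. 175 (2012).

\bibitem[KW]{KW} J. Kahn and A. Wright, \emph{Nearly Fuchsian surface subgroups of finite covolume Kleinian groups}, Duke Math. J. 170 (2021).

\bibitem[Ka]{Ka} H. Kammeyer, \emph{A counterexample to the determinant approximation conjecture}, arXiv:2609.15567.

\bibitem[Le1]{Le1} T. T. Q. L\^e, \emph{Homology torsion growth and Mahler measure}, Comment. Math. Helv. 89 (2014).

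\bibitem[Le2]{Le2} T. T. Q. L\^e, \emph{Growth of homology torsion in finite coverings and hyperbolic volume}, Ann. Inst. Fourier 68 (2018); arXiv:1412.7758.

\bibitem[Li]{Liu} Y. Liu, \emph{Immersing quasi-Fuchsian surfaces of odd Euler characteristic in closed hyperbolic 3-manifolds}, J. Differential Geom. 111 (2019).

\bibitem[Lu1]{Lu1} W. L\"uck, \emph{$L^2$-invariants: theory and applications to geometry and $K$-theory}, Springer, 2002.

\bibitem[Lu2]{Lu2} W. L\"uck, \emph{Approximating $L^2$-invariants and homology growth}, Geom. Funct. Anal. 23 (2013).

\bibitem[MT]{MT} M. Magee and J. Thomas, \emph{Strongly convergent unitary representations of right-angled Artin groups}, arXiv:2308.00863.

\bibitem[Ma]{Ma} B. Maskit, \emph{Kleinian groups}, Springer, 1988.

\bibitem[Os]{Os} D. Osin, \emph{Relatively hyperbolic groups: intrinsic geometry, algebraic properties, and algorithmic problems}, Mem. Amer. Math. Soc. 179 (2006).

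\bibitem[PW]{PW} P. Przytycki and D. Wise, \emph{Mixed 3-manifolds are virtually special}, J. Amer. Math. Soc. 31 (2018).

\bibitem[SW]{SW} M. Sageev and D. Wise, \emph{Cores for quasiconvex actions}, Proc. Amer. Math. Soc. 143 (2015).

\bibitem[Sc]{Sc} P. Scott, \emph{Subgroups of surface groups are almost geometric}, J. London Math. Soc. 17 (1978).

\bibitem[Sul]{Sul} D. Sullivan, \emph{Entropy, Hausdorff measures old and new, and limit sets of geometrically finite Kleinian groups}, Acta Math. 153 (1984).

\bibitem[Su1]{Sun1} H. Sun, \emph{Virtual homological torsion of closed hyperbolic 3-manifolds}, J. Differential Geom. 100 (2015).

\bibitem[Su2]{Sun2} H. Sun, \emph{Virtual domination of 3-manifolds}, Geom. Topol. 19 (2015).

\bibitem[Wi]{Wi} D. Wise, \emph{The structure of groups with a quasiconvex hierarchy}, Ann. of Math. Studies 209, Princeton, 2021.

\bibitem[Xu]{Xu} X. Xu, \emph{Profinite rigidity in lattices of $\mathrm{PSL}(2,\mathbb C)$}, arXiv:2608.07350.

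\end{thebibliography}

\end{document}
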